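\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{mathtools}
\usepackage[top=1in, bottom=1in, left=2.5cm, right=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{example}[para]{Example}

\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lem}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{remark}
\newtheorem{rem}[para]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rH}{\mathrm{H}}
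\newcommand{\red}{\mathrm{red}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\fppf}{\mathrm{fppf}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\title{Brauer groups of singular proper schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a scheme proper over \(\bbZ\), for instance a proper scheme over a finite field, with arbitrary
singularities. Artin's conjecture predicts that \(\Br(X)\) is finite. We prove that for every proper
surjection \(Y\to X\) the kernel of \(\rH^2(X,\Gm)\to\rH^2(Y,\Gm)\) is finitely generated. Hence Artin's
conjecture holds for all proper schemes once it holds for the regular ones, and over finite fields it is
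equivalent to the Tate conjecture for smooth projective surfaces. We also extend the theorem of
Artin--Tate and Milne on the zeta function at \(s=1\) to every proper scheme of dimension at most two over
a finite field. The formula acquires a second regulator, which is trivial in the smooth case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:introduction}

Let \(X\) be a smooth projective surface over \(k=\bbF_q\). The Brauer group \(\Br(X)=\rH^2(X,\Gm)\) is
torsion and depends only on the function field. By the work of Artin--Tate \cite{Tate66a} and Milne
\cite{Milne75} the following statements are equivalent, and each is a form of the Tate conjecture for \(X\):

\begin{enumerate}[(a)]
\item The group \(\Br(X)\) is finite.
\item The zeta function \(\zeta(X,s)\) has a pole of order \(\rk\Pic(X)\) at \(s=1\).
\end{enumerate}

When they hold, the order of \(\Br(X)\) appears in the leading coefficient of \(\zeta(X,s)\). This is the
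Artin--Tate formula.

Artin asked whether \(\Br(X)\) is finite for \emph{every} scheme \(X\) proper over \(\bbZ\)
\cite[IV.2.19]{Milne80}, and the affirmative answer is known as Artin's conjecture. For regular \(X\) its
place among the other conjectures is understood. Over finite fields it is equivalent to the Tate conjecture
for divisors, and de Jong and Morrow reduced it to surfaces \cite[Theorem~4.3]{Morrow19}. For regular
schemes flat over \(\bbZ\), Qin reduced it to dimension three \cite[Theorem~1.5]{Qin21}.

For singular \(X\) the group \(\rH^2(X,\Gm)\) need not be torsion, and its torsion subgroup \(\Br(X)\) is not
detected at the generic points. See \cite[Chapter~8]{CTS21}, and \cite{GA22} for pinched varieties. The
closest earlier result on the singular case known to us is due to Shuddhodan and Srinivas. They prove that
\(\Pic\otimes\bbQ_\ell\) descends along proper hypercovers of proper schemes over \(\overline k\), and deduce
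that the Tate conjecture for divisors on smooth proper varieties implies its analogue for reduced proper
\(k\)-schemes \cite[Lemma~8.5 and Proposition~8.10]{SS26}. This controls the \(\ell\)-primary part of
\(\Br(X)\) for one prime \(\ell\neq\operatorname{char}k\) at a time. It leaves open the \(p\)-primary part, the
vanishing of almost all primary parts, and mixed characteristic.

This article shows that singularities add nothing to Artin's conjecture, and gives the form that (a), (b)
and the Artin--Tate formula take on a singular surface. For a proper \(k\)-scheme \(X\) of dimension at most
two, write \(\CH_1(X)\) and \(\CH_1(X,1)\) for the cokernel and the kernel of the divisor map from the nonzero
rational functions on the two-dimensional components of \(X\) to the group of \(1\)-cycles. There are pairings
\[
  \Pic(X)\times\CH_1(X)\to\bbZ,\qquad \rH^2(X,\Gm)\times\CH_1(X,1)\to\bbZ .
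\]
The first is the degree, and the second is constructed in \S\ref{sec:pairings}. We show that both are
non-degenerate modulo torsion. Let \(R_1\) and \(R_2\) be the absolute values of their determinants.

\begin{mainthm}\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let \(Y\to X\) be a surjective morphism of schemes proper over \(\bbZ\). Then the kernel of
\(\rH^2(X,\Gm)\to\rH^2(Y,\Gm)\) is finitely generated. In particular, if \(Y\) is regular and \(\Br(Y)\) is
finite, then \(\rH^2(X,\Gm)\) is finitely generated and \(\Br(X)\) is finite.

\item Let \(X\) be a proper \(k\)-scheme of dimension at most two and let \(Y\) be a resolution of \(X_\red\).
Then \(\Br(X)\to\Br(Y)\) has finite kernel and cokernel. The group \(\Br(X)\) is finite if and only if
\[
  \ord_{s=1}\zeta(X,s)=\rk\rH^2(X,\Gm)-\rk\Pic(X),
\]
and in that case the leading coefficient of \(\zeta(X,s)\) with respect to \(1-q^{1-s}\) is
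\begin{equation}\label{eq:AT}
  \pm\,q^{\chi(X,\cO_X)}\cdot
  \frac{|\Pic(X)_\tors|\cdot|\CH_1(X)_\tors|}{|\cO(X)^\times|\cdot|\Br(X)|\cdot|\CH_1(X,1)_\tors|}
  \cdot\frac{R_2}{R_1}.
\end{equation}
\end{enumerate}
\end{mainthm}

The two parts are Theorems~\ref{thm:main} and~\ref{thm:surfaces}. In both, \(X\) may be reducible,
non-reduced and non-projective, and no prime is excluded. A different description of special values for
singular varieties was given by Geisser \cite{Geisser06}, assuming resolution of singularities and the
conjectures of Tate and Beilinson. It is in terms of arithmetic cohomology groups built from the
\(\mathrm{eh}\)-topology. Those groups do not see nilpotents, and in general they do not recover \(\Pic(X)\)
or \(\Br(X)\).

\emph{Strategy of the proof.} The obstructions to descending the triviality of a class in \(\rH^i(-,\Gm)\)
lie in cohomology of lower degree on auxiliary proper schemes. Units are finitely generated by Dirichlet's
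theorem. This gives the finite generation of the Picard groups of all proper schemes, which in turn gives
(1). To make this precise we refine a proper surjection by a composite of a nilpotent immersion, a blow-up
and a finite flat cover. The blow-up is the essential case, since \(\Gm\) does not satisfy proper base
change. We show that excision holds in low degrees after a single thickening of the centre
(Proposition~\ref{prop:excision}). The combination of flattening with thickened centres is borrowed from
work on pro-cdh descent in \(K\)-theory \cite{Morrow16,KST18}.

On a surface the same argument yields a full Mayer--Vietoris sequence. The two pairings put it in duality
with the localisation sequence for \(1\)-cycles. Both the zeta function and the expression \eqref{eq:AT} are
then multiplicative in blow-up squares, and (2) follows from the smooth case.

\emph{Necessity of the hypotheses.} The kernel in (1) can have positive rank, already for the union of the
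coordinate planes in \(\bbP^3_k\). For that surface \(\zeta(X,s)\) has a zero at \(s=1\), so (b) does need the
correction in (2) (Example~\ref{ex:tetrahedron}). The kernel can be an infinite torsion group if \(X\) is only
of finite type over \(\bbZ\), or is proper over \(\bbQ\) (Example~\ref{ex:sharp}).

\emph{Relation to the Tate conjecture.} We do not prove Artin's conjecture itself. Its regular case contains
the Tate conjecture for divisors over finite fields, and we have nothing to add there. What the theorem
gives is that the conjecture, in the generality in which it was posed, is equivalent to two special cases:
smooth projective surfaces over finite fields, and regular proper flat \(\bbZ\)-schemes of dimension three
(Corollary~\ref{cor:artin}). It also proves the conjecture outright for every proper \(k\)-scheme whose
components are dominated by products of curves and abelian varieties (Corollary~\ref{cor:generic}).

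\section{Setup and Preliminaries}
\label{sec:setup}

\begin{para}[Conventions]\label{para:conventions}
A \emph{proper scheme} is a scheme proper over \(\Spec\bbZ\), with no flatness assumption. The letter \(k\)
denotes a finite field with \(q\) elements. Degrees and Euler characteristics on \(k\)-schemes are taken over
\(k\). Cohomology is \'etale unless another topology is indicated, and \(\Br(T):=\rH^2(T,\Gm)_\tors\). The
Brauer group defined by Azumaya algebras is a subgroup of \(\Br(T)\), so it is finite whenever \(\Br(T)\) is.
If \(T\) is regular and noetherian, then \(\rH^2(T,\Gm)\) injects into the product of the Brauer groups of the
generic points, and so equals \(\Br(T)\) \cite[II, Corollaire~1.8]{Gro68}. For an abelian group \(A\) we put
\(\rk A=\dim_\bbQ A\otimes\bbQ\). A \emph{resolution} of a reduced scheme is a proper birational morphism to
it from a regular scheme.
\end{para}

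\begin{para}[Results used]\label{para:inputs}
We use the following four theorems.
\begin{enumerate}[(A)]
\item Every integral proper scheme is the image of a generically finite morphism from an integral regular
scheme projective over \(\bbZ\) \cite[Theorems~4.1 and~8.2]{deJong96}.
\item The Picard group of a regular scheme of finite type over \(\bbZ\) is finitely generated \cite{Kahn06}.
\item A reduced \(k\)-scheme of finite type and dimension at most two has a resolution which is the blow-up
of a nowhere dense closed subscheme. Indeed it is resolved by a sequence of blow-ups with centres over the
singular locus \cite{CJS20}, and the composite of such a sequence is again a blow-up with centre in the
singular locus \cite[I, Lemme~5.1.4]{RG71}.
\item (Artin) Let \(A\) be a strictly henselian excellent local ring and let \(W\to\Spec A\) be proper. If \(W\)
is regular of dimension at most two and the closed fibre has dimension at most one, then \(\Br(W)=0\)
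\cite[III, Th\'eor\`eme~3.1]{Gro68}, \cite[Theorem~1.8 and Corollary~1.10]{CTOP02}.
\end{enumerate}
\end{para}

\begin{para}[Twisted line bundles]\label{para:gerbes}
Let \(\cG\) be a \(\Gm\)-gerbe on \(T\) with class \(\beta\in\rH^2(T,\Gm)\), and let \(S\) be a \(T\)-scheme. A
\emph{line bundle of weight \(m\) on \(S\)} is an invertible sheaf on \(\cG\times_TS\) on which the inertia group
\(\Gm\) acts through the \(m\)-th power. One exists if and only if \(m\beta|_S=0\). Weights add under tensor
product, and line bundles of weight \(0\) are ordinary line bundles on \(S\). We refer to \cite{Lieblich08} for
this language.
\end{para}

\begin{para}[Relative units]\label{para:relative}
Let \(i\colon Z\to T\) be a closed immersion with ideal \(I\). The map \(\Gm\to i_*\Gm\) of \'etale sheaves on
\(T\) is surjective, and we write \(\cU_I\) for its kernel. Since \(i_*\) is exact, there is a long exact sequence
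\begin{equation}\label{eq:relative}
  \cdots\to\rH^j(T,\cU_I)\to\rH^j(T,\Gm)\to\rH^j(Z,\Gm)\xrightarrow{\ \partial\ }\rH^{j+1}(T,\cU_I)\to\cdots.
\end{equation}
The group \(\rH^1(T,\cU_I)\) classifies line bundles on \(T\) with a trivialisation on \(Z\). The group
\(\rH^2(T,\cU_I)\) classifies \(\Gm\)-gerbes on \(T\) with a trivialisation on \(Z\), that is, with a line bundle of
weight one on \(Z\). Up to a sign fixed by conventions, \(\partial\) sends \(L\in\Pic(Z)\) to the trivial gerbe
with its standard trivialisation on \(Z\) tensored by \(L\).
\end{para}

\begin{lem}\label{lem:nil}
Let \(T\) be a proper scheme. For every \(j\), the kernel of \(\rH^j(T,\Gm)\to\rH^j(T_\red,\Gm)\) is finitely
generated. The group \(\rH^0(T,\Gm)\) is finitely generated.
\end{lem}

\begin{proof}
The immersion \(T_\red\to T\) is a composite of finitely many immersions with square-zero ideal. If \(I^2=0\),
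then \(x\mapsto1+x\) identifies \(I\) with \(\cU_I\), and the cohomology groups of a coherent sheaf on a proper
scheme are finitely generated. The first assertion thus follows from \eqref{eq:relative}. The ring
\(\cO(T_\red)\) is a finite reduced \(\bbZ\)-algebra. It embeds in a finite product of finite fields and rings
of integers of number fields, so its unit group is finitely generated by Dirichlet's theorem.
\end{proof}

\begin{para}[Discriminants]\label{para:disc}
Call a pairing \(A\times B\to\bbZ\) of abelian groups of finite rank \emph{non-degenerate} if it becomes
perfect after tensoring with \(\bbQ\). If moreover \(A\) and \(B\) are finitely generated, put
\[
  \Delta(A,B)=\frac{|\det\langle a_i,b_j\rangle|}{|A_\tors|\cdot|B_\tors|},
\]
where \((a_i)\) and \((b_j)\) are bases of \(A/A_\tors\) and \(B/B_\tors\). The empty determinant is \(1\), so
\(\Delta(A,0)=|A|^{-1}\) for finite \(A\). The next lemma is standard, compare \cite[\S1]{LRS22}.
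\end{para}

\begin{lem}\label{lem:disc}
Let \(0\to A_0\to\dots\to A_r\to0\) and \(0\leftarrow B_0\leftarrow\dots\leftarrow B_r\leftarrow0\) be exact
sequences of finitely generated abelian groups. Suppose given non-degenerate pairings
\(A_i\times B_i\to\bbZ\) for which each map \(A_i\to A_{i+1}\) is adjoint, up to sign, to \(B_{i+1}\to B_i\). Then
\(\prod_i\Delta(A_i,B_i)^{(-1)^i}=1\).
\end{lem}

\begin{proof}
For a finitely generated group \(A\), give \(A_\bbR\) the Haar measure for which the image of \(A\) has covolume
\(|A_\tors|\). Let \(0\to A'\to A\to A''\to0\) be exact. The image of \(A'\) has index
\(|A'_\tors||A''_\tors|/|A_\tors|\) in the intersection of \(A'_\bbR\) with the image of \(A\). Hence the measure
on \(A_\bbR\) is the product of the measures on \(A'_\bbR\) and \(A''_\bbR\). Splitting the given sequences into
short ones, we see that the exact complexes \((A_{i,\bbR})\) and \((B_{i,\bbR}^\vee)\), the latter with the dual
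measures, both have determinant of absolute value \(1\). After a change of signs the pairings define an
isomorphism between these complexes, so the alternating product of the absolute Jacobians of the maps
\(A_{i,\bbR}\to B_{i,\bbR}^\vee\) is \(1\). The \(i\)-th of these is \(\Delta(A_i,B_i)\).
\end{proof}

\section{Main Result}
\label{sec:main-result}

\begin{thm}\label{thm:main}
Let \(f\colon Y\to X\) be a surjective morphism of proper schemes. Then \(\Pic(X)\) and the kernel of
\(f^*\colon\rH^2(X,\Gm)\to\rH^2(Y,\Gm)\) are finitely generated.
\end{thm}

The assertion on \(\Pic(X)\) is a step of the proof, and we claim no novelty for it. See
\cite[Exp.~XII and XIII]{SGA6} and \cite{Brochard12} for finiteness theorems on Picard groups. The proof is
given in \S\ref{sec:proof}. We first draw the consequences for Artin's conjecture.

\begin{cor}\label{cor:generic}
Let \(X\) be a proper scheme with reduced irreducible components \(X_1,\dots,X_r\).
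\begin{enumerate}[label=\textup{(\roman*)}]
\item For each \(i\), let \(K_i\) be a finitely generated extension of the function field of \(X_i\). Then the
kernel of \(\rH^2(X,\Gm)\to\prod_i\Br(K_i)\) is finitely generated. In particular only finitely many classes
in \(\Br(X)\) vanish at all generic points.
\item Suppose that for each \(i\) there is a dominant rational map \(V_i\dashrightarrow X_i\), where \(V_i\) is
an integral regular proper scheme with \(\Br(V_i)\) finite. Then \(\rH^2(X,\Gm)\) is finitely generated,
\(\Br(X)\) is finite, and for every prime \(\ell\), invertible on \(X\) or not,
\[
  \Pic(X)\otimes\bbZ_\ell\xrightarrow{\ \sim\ }\varprojlim_n\rH^2_\fppf(X,\mu_{\ell^n}).
\]
\item The conclusions of \textup{(ii)} hold if \(X\) is a \(k\)-scheme and each \(X_i\) is dominated by a
product of curves and abelian varieties over a finite field.
\end{enumerate}
\end{cor}

\begin{proof}
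Choose an integral scheme projective over \(X_i\) with function field \(K_i\), and apply (A) to it. We get an
integral regular proper scheme \(Y_i\), surjecting onto \(X_i\), whose function field contains \(K_i\). A class
which vanishes in \(\Br(K_i)\) vanishes on \(Y_i\) by (\ref{para:conventions}). So (i) follows from
Theorem~\ref{thm:main} for \(\coprod Y_i\to X\).

For (ii), let \(K_i\) be the function field of \(V_i\). The rational map is defined on an open subset
\(V_i^\circ\) whose complement has codimension at least two, and \(\Br(V_i^\circ)=\Br(V_i)\) by purity
\cite{Ces19}. Hence the map in (i) has finite image, and \(\rH^2(X,\Gm)\) is finitely generated. The Kummer
sequence gives exact sequences
\[
  0\to\Pic(X)/\ell^n\to\rH^2_\fppf(X,\mu_{\ell^n})\to\Br(X)[\ell^n]\to0 .
\]
In the limit the left term becomes \(\Pic(X)\otimes\bbZ_\ell\), since \(\Pic(X)\) is finitely generated, and the
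right term becomes zero.

For a smooth projective variety over a finite field, the Tate conjecture for divisors is equivalent to the
finiteness of the Brauer group (see \cite{Milne86} and \cite[\S1]{Qin21}). It holds for products of curves
and abelian varieties \cite[Theorem~4]{Tate66b}. This gives (iii).
\end{proof}

\begin{cor}\label{cor:artin}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Artin's conjecture for proper schemes of dimension at most \(d\) is equivalent to Artin's conjecture
for regular projective \(\bbZ\)-schemes of dimension at most \(d\).
\item Artin's conjecture for all proper schemes over finite fields is equivalent to the Tate conjecture for
smooth projective surfaces over finite fields.
\item Artin's conjecture holds for all proper schemes if and only if it holds for smooth projective
surfaces over finite fields and for regular proper flat \(\bbZ\)-schemes of dimension three.
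\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from (A) and Corollary~\ref{cor:generic}(ii). A connected regular projective
\(\bbZ\)-scheme is either smooth over a finite field or flat over \(\bbZ\). The Tate conjecture for smooth
projective surfaces over finite fields implies the Tate conjecture for divisors on all smooth projective
varieties over finite fields \cite[Theorem~4.3]{Morrow19}. The finiteness of the Brauer group for regular
proper flat \(\bbZ\)-schemes of dimension three implies it in every dimension \cite[Theorem~1.5]{Qin21}.
Together with (A) and Corollary~\ref{cor:generic}(ii), these two results give (ii) and (iii).
\end{proof}

\begin{para}[Invariants of a surface]\label{para:invariants}
Let \(T\) be a proper \(k\)-scheme of dimension at most two. In \S\ref{sec:pairings} we define finitely
generated groups \(\CH_1(T)\) and \(\CH_1(T,1)\), and pairings
\begin{equation}\label{eq:pairings}
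  \Pic(T)\times\CH_1(T)\to\bbZ,\qquad\rH^2(T,\Gm)\times\CH_1(T,1)\to\bbZ .
\end{equation}
Say that \(T\) \emph{satisfies duality} if both are non-degenerate. In that case \(\rH^2(T,\Gm)/\Br(T)\) embeds
in \(\Hom(\CH_1(T,1),\bbZ)\), so it is finitely generated, and we put
\[
  r(T)=\rk\rH^2(T,\Gm)-\rk\Pic(T).
\]
If in addition \(\Br(T)\) is finite, we put
\[
  \Lambda(T)=\frac{q^{\chi(T,\cO_T)}}{|\cO(T)^\times|}\cdot
  \frac{\Delta\bigl(\rH^2(T,\Gm),\CH_1(T,1)\bigr)}{\Delta\bigl(\Pic(T),\CH_1(T)\bigr)} .
\]
This is the absolute value of \eqref{eq:AT}. Finally, with \(e=\ord_{s=1}\zeta(T,s)\), put
\[
  \zeta^*(T)=\lim_{s\to1}\bigl|(1-q^{1-s})^{-e}\zeta(T,s)\bigr| .
\]
\end{para}

\begin{thm}\label{thm:surfaces}
Let \(X\) be a proper \(k\)-scheme of dimension at most two, and let \(Y\) be a resolution of \(X_\red\). Then \(X\)
satisfies duality, and \(\Br(X)\to\Br(Y)\) has finite kernel and cokernel. The following are equivalent:
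\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item \(\Br(X)\) is finite;
\item the \(\ell\)-primary part of \(\Br(X)\) is finite for some prime \(\ell\);
\item \(\ord_{s=1}\zeta(X,s)=r(X)\);
\item the Tate conjecture holds for the two-dimensional components of \(Y\).
\end{enumerate}
When they hold, \(\zeta^*(X)=\Lambda(X)\).
\end{thm}

\section{Excision for blow-ups}
\label{sec:excision}

In this section \(X\) is a noetherian scheme, \(I\subset\cO_X\) is a coherent ideal, and \(f\colon Y\to X\) is the
blow-up of \(I\). The ideal \(J=I\cO_Y=\cO_Y(1)\) is invertible and \(f\)-ample. By Serre's theorems
\cite[III, 2.2.1 and 2.3.1]{EGA} we can fix \(n\geq1\) such that
\begin{equation}\label{eq:serre}
  I^j\xrightarrow{\ \sim\ }f_*J^j\quad\text{and}\quad R^if_*J^j=0\qquad\text{for all }j\geq n,\ i>0 .
\end{equation}
Let \(Z\subset X\) and \(E=Y\times_XZ\) be the closed subschemes defined by \(I^n\) and \(J^n\), and put
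\(\cU_X=\cU_{I^n}\) and \(\cU_Y=\cU_{J^n}\). We call \((X,Y,Z,E)\) a \emph{thick blow-up square}.

\begin{prop}\label{prop:excision}
For a thick blow-up square, \(\cU_X\to f_*\cU_Y\) is an isomorphism and \(R^1f_*\cU_Y=0\).
\end{prop}

\begin{proof}
We check this on stalks. Blow-ups and \eqref{eq:serre} are preserved by flat base change, so we may assume
that \(X=\Spec A\) with \(A\) strictly henselian. If \(I=A\), then \(f\) is an isomorphism. Otherwise the closed
fibre of \(f\) is contained in \(E\). Every nonempty closed subset of \(Y\) meets the closed fibre, so a section
of a line bundle on \(Y\) which generates along \(E\) generates everywhere. In particular
\[
  \rH^0(Y,\cU_Y)=1+\rH^0(Y,J^n)=1+I^n=\rH^0(X,\cU_X).
\]

An element of \(\rH^1(Y,\cU_Y)\) is a line bundle \(L\) on \(Y\) with a generating section \(\tau\) of \(L|_E\). It is
zero if \(\tau\) lifts to a section of \(L\), since any lift generates \(L\). So it suffices to show that
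\(\rH^1(Y,J^nL)=0\). As \(L\) is trivial modulo \(J\), we have \(J^jL/J^{j+1}L\cong J^j/J^{j+1}\). By
\eqref{eq:serre} this sheaf has no \(\rH^1\) for \(j\geq n\). Hence
\[
  \rH^1(Y,J^{j+1}L)\longrightarrow\rH^1(Y,J^jL)
\]
is surjective for all \(j\geq n\). Since \(J\) is ample, these groups vanish for \(j\gg0\). They therefore vanish
for \(j=n\).
\end{proof}

\begin{cor}\label{cor:excision}
For a thick blow-up square and \(i\in\{1,2\}\), the kernel of
\[
  \rH^i(X,\Gm)\longrightarrow\rH^i(Y,\Gm)\oplus\rH^i(Z,\Gm)
\]
is a subquotient of \(\rH^{i-1}(E,\Gm)\).
\end{cor}

\begin{proof}
By Proposition~\ref{prop:excision} and the Leray spectral sequence, the map
\(f^*\colon\rH^i(X,\cU_X)\to\rH^i(Y,\cU_Y)\) is injective for \(i\leq2\). Let \(P\) be the subgroup of
\(\rH^i(X,\cU_X)\) consisting of the classes which vanish in \(\rH^i(Y,\Gm)\). By \eqref{eq:relative} for
\((X,Z)\), the kernel in question is the image of \(P\). By \eqref{eq:relative} for \((Y,E)\), the map \(f^*\)
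embeds \(P\) in \(\partial\,\rH^{i-1}(E,\Gm)\).
\end{proof}

We now specialise to dimension at most two. A \emph{resolution square} is a thick blow-up square in which
\(X\) is a reduced proper \(k\)-scheme of dimension at most two, \(Z\) is nowhere dense and \(Y\) is regular. By
(C) every such \(X\) belongs to a resolution square. The schemes \(Z\) and \(E\) have dimension smaller than that
of \(X\), and \(Y\) is a disjoint union of smooth projective \(k\)-schemes of dimension at most two. We recall the
proof of the following well-known fact.

\begin{lem}\label{lem:curves}
If \(T\) is a proper \(k\)-scheme of dimension at most one, then \(\rH^2(T,\Gm)=0\).
\end{lem}

\begin{proof}
Coherent sheaves on \(T\) have no \(\rH^2\), so by \eqref{eq:relative} we may assume \(T\) reduced. The Brauer
groups of finite fields and of smooth projective curves over them vanish. This settles dimension zero. In
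dimension one take a resolution square \((T,Y,Z,E)\). Then \(\rH^2(Y,\Gm)\), \(\rH^2(Z,\Gm)\) and \(\Pic(E)\) all
vanish, and Corollary~\ref{cor:excision} applies.
\end{proof}

\begin{prop}\label{prop:MV}
For a resolution square we have \(R^2f_*\cU_Y=0\), and there is an exact sequence
\begin{equation}\label{eq:MV}
\begin{aligned}
  0&\to\cO(X)^\times\to\cO(Y)^\times\oplus\cO(Z)^\times\to\cO(E)^\times\\
   &\to\Pic(X)\to\Pic(Y)\oplus\Pic(Z)\to\Pic(E)\xrightarrow{\ \delta\ }\rH^2(X,\Gm)\to\Br(Y)\to0 .
\end{aligned}
\end{equation}
Moreover \(\chi(X,\cO_X)+\chi(E,\cO_E)=\chi(Y,\cO_Y)+\chi(Z,\cO_Z)\).
\end{prop}

\begin{proof}
The sheaf \(R^2f_*\cU_Y\) is supported on \(Z\). Let \(A\) be the strict henselisation of \(X\) at a point of \(Z\).
The scheme \(Y_A\) is regular of dimension at most two. Its closed fibre \(F\) lies in \(E_A\) and has dimension
at most one. By (D) we have \(\Br(Y_A)=0\). So by \eqref{eq:relative} the stalk \(\rH^2(Y_A,\cU_Y)\) is the
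cokernel of \(\Pic(Y_A)\to\Pic(E_A)\). We show that this map is surjective, following
\cite[IV, 21.9.12]{EGA}.

Let \(L\in\Pic(E_A)\). After tensoring \(L\) with a high power of \(J\), we may assume that it has a section \(s\)
which does not vanish at any associated point of \(E_A\), nor at any generic point of \(F\). The zero scheme
\(D\) of \(s\) is a Cartier divisor on \(E_A\) meeting \(F\) in finitely many points \(y_1,\dots,y_r\). Hence \(D\) is
finite over \(A\), and \(D=\coprod\Spec\cO_{D,y_i}\). Lift a local equation of \(D\) at \(y_i\) to an element \(t_i\)
of the domain \(\cO_{Y_A,y_i}\). Then \(t_i\neq0\), and \(y_i\) is isolated in the intersection of \(F\) with the
zero scheme of \(t_i\). Since \(A\) is henselian, \(D_i=\Spec\cO_{Y_A,y_i}/(t_i)\) is finite over \(A\) and open in
that zero scheme. It is therefore a Cartier divisor on \(Y_A\), and \(\cO(\sum D_i)\) restricts to \(L\).

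With Proposition~\ref{prop:excision} it follows that \(\rH^i(X,\cU_X)\to\rH^i(Y,\cU_Y)\) is bijective for
\(i\leq2\). The sequences \eqref{eq:relative} for \((X,Z)\) and \((Y,E)\) may be cut off at
\(\rH^2(Z,\Gm)=\rH^2(E,\Gm)=0\) (Lemma~\ref{lem:curves}). They then form a ladder in which every third
vertical map is bijective, and \eqref{eq:MV} is the associated Mayer--Vietoris sequence. The map \(\delta\) is
the composite
\[
  \Pic(E)\xrightarrow{\ \partial\ }\rH^2(Y,\cU_Y)\cong\rH^2(X,\cU_X)\longrightarrow\rH^2(X,\Gm).
\]
The last assertion is the equality \(\chi(X,I^n)=\chi(Y,J^n)\), which follows from \eqref{eq:serre}.
\end{proof}

\section{The two pairings}
\label{sec:pairings}

Throughout this section \(T\) is a proper \(k\)-scheme of dimension at most two.

\begin{para}[One-cycles]\label{para:cycles}
Let \(Z_1(T)\) be the free abelian group on the integral curves in \(T\). Define \(\CH_1(T,1)\) and \(\CH_1(T)\) by
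the exact sequence
\[
  0\to\CH_1(T,1)\to\bigoplus_\eta\kappa(\eta)^\times\xrightarrow{\ \dv_T\ }Z_1(T)\to\CH_1(T)\to0,
\]
where \(\eta\) runs over the generic points of the two-dimensional components. These groups depend only on
\(T_\red\). The divisor map commutes with proper pushforward, and \((L,C)\mapsto\deg(L|_C)\) induces a pairing
\(\Pic(T)\times\CH_1(T)\to\bbZ\) which satisfies the projection formula \cite[\S1.4 and \S2.5]{Fulton}. This is
the first pairing in \eqref{eq:pairings}.

For a resolution square, \(X\) and \(Y\) have the same fields \(\kappa(\eta)\), and the sequence
\(0\to Z_1(E)\to Z_1(Y)\oplus Z_1(Z)\to Z_1(X)\to0\) is exact because \(Y\setminus E\cong X\setminus Z\). The
snake lemma gives an exact sequence
\begin{equation}\label{eq:loc}
\begin{aligned}
  0\to\CH_1(Y,1)\to\CH_1(X,1)&\xrightarrow{\ \dv_Y\ }\CH_1(E)\\
  &\to\CH_1(Y)\oplus\CH_1(Z)\to\CH_1(X)\to0 .
\end{aligned}
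\end{equation}
The group \(\CH_1(Y,1)\) consists of constants, so it is finite, and \(\CH_1(Y)\) is finitely generated by (B).
The groups \(\CH_1(E)\) and \(\CH_1(Z)\) are free on the one-dimensional components. Hence all terms of
\eqref{eq:loc} are finitely generated, and so are \(\CH_1(T)\) and \(\CH_1(T,1)\).
\end{para}

\begin{para}[The second pairing]\label{para:second}
Let \(\beta\in\rH^2(T,\Gm)\) be the class of a gerbe \(\cG\), and let \(u\in\CH_1(T,1)\). Choose a resolution
\(\pi\colon Y\to T_\red\). Since \(\pi^*\beta\) is torsion, there is a line bundle \(M\) of some weight \(m\geq1\) on
\(Y\). By Lemma~\ref{lem:curves} we can also choose a line bundle \(N_W\) of weight one on each integral closed
subscheme \(W\subset T\) of dimension at most one. For an integral curve \(\Gamma\subset Y\) with image \(W\), the
bundle \(M|_\Gamma\otimes\pi^*N_W^{-m}\) has weight zero. Put
\[
  d(\Gamma)=\frac1m\deg\bigl(M|_\Gamma\otimes\pi^*N_W^{-m}\bigr),\qquad
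  \langle\beta,u\rangle=\sum_\Gamma\ord_\Gamma(u)\,d(\Gamma),
\]
the sum being over the components of \(\dv_Y(u)\).
\end{para}

\begin{lem}\label{lem:second}
The number \(\langle\beta,u\rangle\) is an integer which depends only on \(\beta\) and \(u\). It is additive in
each variable.
\end{lem}

\begin{proof}
\emph{Independence of choices.} Replacing \(M\) by a positive power does not change \(d(\Gamma)\). Two choices
of \(M\) of the same weight differ by an ordinary line bundle on \(Y\), which has degree zero on \(\dv_Y(u)\).
Two choices of \(N_W\) differ by an ordinary line bundle \(P\) on \(W\). If \(W\) is a point, then \(P\) is trivial.
If \(W\) is a curve, the sum changes by \(-\deg P\) times the coefficient of \(W\) in
\(\pi_*\dv_Y(u)=\dv_T(u)=0\). Any two resolutions are dominated by a third. If \(g\colon Y'\to Y\) is a morphism
of resolutions and we use \(g^*M\) on \(Y'\), then \(d(\Gamma')=d(g_*\Gamma')\) for every curve
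\(\Gamma'\subset Y'\), and \(g_*\dv_{Y'}(u)=\dv_Y(u)\). So the sum does not depend on \(Y\). Additivity in \(u\) is
clear. Additivity in \(\beta\) follows by taking tensor products of the chosen bundles, with a common weight
\(m\).

\emph{Integrality.} We show that each two-dimensional component \(S\) of \(Y\) contributes an integer. We may
assume that \(u|_S\) is not constant and, after blowing up, that it defines a morphism \(S\to\bbP^1_k\). This
morphism is flat, and \(\dv_S(u)=S_0-S_\infty\) is a difference of two fibres. For \(t\in\{0,\infty\}\) let \(A_t\)
be the strict henselisation of \(\bbP^1_k\) at \(t\). By (D) there is a line bundle \(P_t\) of weight one on
\(S_{A_t}\). The ordinary line bundle \(M\otimes P_t^{-m}\) has the same degree \(e_t\) on the two fibres of
\(S_{A_t}\to\Spec A_t\). On the base change to \(\overline k\) of a component \(\Gamma\) of \(S_t\), the bundles
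\(P_t\) and \(\pi^*N_{\pi(\Gamma)}\) differ by an ordinary line bundle. Extending \(d\) linearly, we get
\[
  e_t\equiv m\,d(S_t)\pmod m .
\]
Now embed \(A_0\) and \(A_\infty\) in an algebraic closure of \(k(\bbP^1)\). On the resulting geometric generic
fibre, \(P_0\) and \(P_\infty\) differ by an ordinary line bundle, so \(e_0\equiv e_\infty\pmod m\). Hence
\(d(S_0)-d(S_\infty)\) is an integer.
\end{proof}

This defines the second pairing in \eqref{eq:pairings}. By construction both pairings on \(T\) are obtained
from those on \(T_\red\) by restriction.

\begin{prop}\label{prop:adjoint}
For a resolution square, pair the last five nonzero terms of \eqref{eq:MV} with the five nonzero terms of
\eqref{eq:loc}, taken in the opposite order. Then corresponding maps are adjoint up to sign.
\end{prop}

\begin{proof}
For the maps between Picard groups this is the projection formula. If \(u\in\CH_1(Y,1)\), then \(\dv_Y(u)=0\).
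So \(u\) pairs to zero with every class on \(Y\), and its image in \(\CH_1(X,1)\) pairs to zero with every class
on \(X\). It remains to treat \(\delta\).

Let \(L\in\Pic(E)\) and \(u\in\CH_1(X,1)\). By the definition of \(\delta\) and (\ref{para:relative}), the class
\(\delta(L)\) is represented by a gerbe on \(X\) which has line bundles \(N\) on \(Z\) and \(M\) on \(Y\), both of weight
one, with
\[
  M|_E\otimes f^*N^{-1}\cong L^{\epsilon}.
\]
Here \(\epsilon=\pm1\) depends only on conventions. In (\ref{para:second}) take \(N_W=N|_W\) for \(W\subset Z\).
The cycle \(\dv_Y(u)\) is supported on \(E\), and \(d(\Gamma)=\epsilon\deg(L|_\Gamma)\) for \(\Gamma\subset E\).
Therefore \(\langle\delta(L),u\rangle=\epsilon\,\langle L,\dv_Y(u)\rangle\).
\end{proof}

\section{The smooth projective case}
\label{sec:smooth}

This section restates the classical special value formulas in the notation of (\ref{para:invariants}).

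\begin{prop}\label{prop:smooth}
Let \(T\) be a smooth projective \(k\)-scheme of dimension at most two. Then \(T\) satisfies duality, conditions
\textup{(i)--(iv)} of Theorem~\ref{thm:surfaces} are equivalent for \(X=Y=T\), and they imply
\(\zeta^*(T)=\Lambda(T)\). They hold if \(\dim T\leq1\).
\end{prop}

\begin{proof}
Both groups in the second pairing are torsion. The first pairing is non-degenerate because a numerically
trivial line bundle on a smooth projective curve or surface over a finite field is torsion. Thus \(T\)
satisfies duality, and \(r(T)=-\rho\) with \(\rho=\rk\Pic(T)\). On each connected component one has
\(\ord_{s=1}\zeta\leq r\) \cite{Tate66a}, so (iii) holds for \(T\) if and only if it holds for every component.
We may therefore assume \(T\) connected. Let \(d=[\cO(T):k]\). Replacing \(k\) by \(\cO(T)\) does not change
\(\zeta(T,s)\) or \(q^{\chi(T,\cO_T)}\). It divides degrees by \(d\), so it multiplies \(\Lambda(T)\) by \(d^\rho\).
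Under (iii) it also multiplies \(\zeta^*(T)\) by \(d^\rho\). So we may assume \(T\) geometrically connected.

If \(T\) is a point, then \(\zeta(T,1)=q/(q-1)=\Lambda(T)\). If \(T\) is a curve of genus \(g\) and class number
\(h\), then \(\zeta(T,s)\) has a simple pole at \(s=1\) and \(\zeta^*(T)=q^{1-g}h/(q-1)\). This equals \(\Lambda(T)\),
because \(T\) has a divisor of degree one.

Let \(T\) be a surface, with Picard variety \(A\) of dimension \(g\). Then
\[
  \zeta(T,s)=\frac{P_1(q^{-s})\,P_1(q^{1-s})}{(1-q^{-s})\,P_2(q^{-s})\,(1-q^{2-s})},
\]
with \(P_1(1)=|A(k)|\) and \(P_1(q^{-1})=q^{-g}|A(k)|\). The theorem of Artin--Tate and Milne
(\cite[Theorem~5.2]{Tate66a}, \cite{Milne75}; see \cite{Milne86} and \cite[\S1]{LRS22} for the statement in
every characteristic) says that (i)--(iv) are equivalent, and that they imply
\[
  \lim_{s\to1}\frac{|P_2(q^{-s})|}{|1-q^{1-s}|^\rho}
  =\frac{|\Br(T)|\cdot R}{q^{\chi(T,\cO_T)-1+g}\,|\NS(T)_\tors|^2}.
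\]
Here \(\NS(T)=\Pic(T)/A(k)\), and \(R\) is the absolute determinant of the intersection form. Since
\(|\Pic(T)_\tors|=|A(k)|\cdot|\NS(T)_\tors|\), we get
\[
  \zeta^*(T)=\frac{q^{\chi(T,\cO_T)}\,|\Pic(T)_\tors|^2}{(q-1)^2\,|\Br(T)|\,R}.
\]
This is \(\Lambda(T)\), because \(\CH_1(T)=\Pic(T)\) and \(\CH_1(T,1)=\cO(T)^\times=k^\times\).
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

We first prove Theorem~\ref{thm:main}, for which Lemma~\ref{lem:nil} and Corollary~\ref{cor:excision} are
the only results needed from the preceding sections. We then use \S\S\ref{sec:excision}--\ref{sec:pairings}
to reduce Theorem~\ref{thm:surfaces} to Proposition~\ref{prop:smooth}.

\medskip\noindent\textbf{Descent along proper surjections.}\par\smallskip

\begin{prop}\label{prop:descent}
Let \(i\in\{1,2\}\). Assume that \(\rH^j(T,\Gm)\) is finitely generated for every proper scheme \(T\) and every
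\(j<i\). Then for every surjective morphism \(f\colon Y\to X\) of proper schemes, the kernel \(K(f)\) of
\(\rH^i(X,\Gm)\to\rH^i(Y,\Gm)\) is finitely generated.
\end{prop}

\begin{proof}
Call a morphism \(f\) of proper schemes \emph{good} if \(K(f)\) is finitely generated. The exact sequence
\(0\to K(f)\to K(f\circ g)\to K(g)\) shows that a composite of good morphisms is good, and that \(f\) is good
whenever some \(f\circ g\) is good.

\emph{Finite flat covers.} Suppose that \(f\) is finite, flat and surjective, and let \(Y_a\) be the
\((a+1)\)-fold fibre power of \(Y\) over \(X\). The \'etale and fppf cohomology groups of \(\Gm\) agree
\cite[III, Th\'eor\`eme~11.7]{Gro68}, so there is a spectral sequence
\[
  E_1^{a,b}=\rH^b(Y_a,\Gm)\Longrightarrow\rH^{a+b}(X,\Gm).
\]
It gives \(K(f)\) a finite filtration whose graded pieces are subquotients of the groups
\(\rH^b(Y_{i-b},\Gm)\) with \(0\leq b<i\). The \(Y_a\) are proper schemes, so \(f\) is good by the hypothesis.

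\emph{The general case.} We argue by induction on \(\dim X\), starting from the empty scheme. The morphism
\(X_\red\to X\) is good by Lemma~\ref{lem:nil}, so after base change we may assume \(X\) reduced. Choose a
closed point in the fibre of \(f\) over each generic point of \(X\), and replace \(Y\) by the reduced closure of
these points. Then \(f\) is finite, flat and surjective over a dense open subset \(U\subset X\).

By the flattening theorem \cite[I, Th\'eor\`eme~5.2.2]{RG71} there is a blow-up \(b\colon X'\to X\), with
centre disjoint from \(U\), such that the strict transform \(f'\colon Y'\to X'\) of \(f\) is flat. The fibre
dimension of a proper flat morphism is locally constant, and \(U\) is dense in \(X'\). So \(f'\) is finite, flat
and surjective, hence good. Since \(b\circ f'\) factors through \(f\), it remains to show that \(b\) is good.

Complete \(b\) to a thick blow-up square \((X,X',Z,E)\). The subscheme \(Z\) is nowhere dense, so
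\(\dim Z<\dim X\). The morphism \(b\) is surjective, and so is its base change \(b_Z\colon E\to Z\). By induction
\(K(b_Z)\) is finitely generated. Restriction to \(Z\) defines a map \(K(b)\to K(b_Z)\). By
Corollary~\ref{cor:excision} its kernel is a subquotient of \(\rH^{i-1}(E,\Gm)\), which is finitely generated
by the hypothesis. Thus \(b\) is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:nil} the hypothesis of Proposition~\ref{prop:descent} holds for \(i=1\). Let \(T\) be a
proper scheme. Applying (A) to its reduced components gives a surjection \(T'\to T\) from a regular proper
scheme. The kernel of \(\Pic(T)\to\Pic(T')\) is finitely generated by the proposition, and \(\Pic(T')\) is
finitely generated by (B). So \(\Pic(T)\) is finitely generated for every proper scheme \(T\). The hypothesis
of Proposition~\ref{prop:descent} now holds for \(i=2\), and its conclusion is the second assertion.
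\end{proof}

\medskip\noindent\textbf{Reduction to smooth surfaces.}\par\smallskip

\begin{lem}\label{lem:nil-surfaces}
Let \(T\) be a proper \(k\)-scheme of dimension at most two such that \(T_\red\) satisfies duality. Then \(T\)
satisfies duality, \(r(T)=r(T_\red)\), and \(\Br(T)\to\Br(T_\red)\) is surjective with finite kernel. If these
Brauer groups are finite, then \(\Lambda(T)=\Lambda(T_\red)\).
\end{lem}

\begin{proof}
It suffices to compare \(T\) with a closed subscheme \(T'\) defined by an ideal \(I\) of square zero. The sequence
\eqref{eq:relative} reads
\[
\begin{aligned}
  0&\to\rH^0(T,I)\to\cO(T)^\times\to\cO(T')^\times\to\rH^1(T,I)\to\Pic(T)\to\Pic(T')\\
   &\to\rH^2(T,I)\to\rH^2(T,\Gm)\to\rH^2(T',\Gm)\to0,
\end{aligned}
\]
and the groups \(\rH^j(T,I)\) are finite. The schemes \(T\) and \(T'\) have the same cycle groups and compatible
pairings. This proves all assertions but the last. For the last, pair the unit groups and the groups
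\(\rH^j(T,I)\) with zero and apply Lemma~\ref{lem:disc}. We obtain
\[
  q^{-\chi(T,\cO_T)}\Lambda(T)=q^{-\chi(T,I)}\cdot q^{-\chi(T',\cO_{T'})}\Lambda(T'),
\]
and the powers of \(q\) cancel.
\end{proof}

\begin{lem}\label{lem:blowup-surfaces}
Let \((X,Y,Z,E)\) be a resolution square in which \(Z\) and \(E\) satisfy duality. Then \(X\) satisfies duality,
\(\Br(X)\to\Br(Y)\) has finite kernel and cokernel, and
\[
  r(X)+r(E)=r(Y)+r(Z).
\]
If \(\Br(Y)\) is finite, then \(\Lambda(X)\Lambda(E)=\Lambda(Y)\Lambda(Z)\).
\end{lem}

\begin{proof}
The scheme \(Y\) satisfies duality by Proposition~\ref{prop:smooth}. The unit groups in \eqref{eq:MV} are
finite. By Proposition~\ref{prop:adjoint}, the pairings define, up to signs, a morphism from
\eqref{eq:MV}\({}\otimes\bbQ\) to the dual of \eqref{eq:loc}\({}\otimes\bbQ\). It is bijective on the terms
attached to \(Y\), \(Z\) and \(E\). By the five lemma \(X\) satisfies duality. Taking ranks in \eqref{eq:MV} gives
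the formula for \(r\).

By \eqref{eq:MV}, the kernel of \(\Br(X)\to\Br(Y)\) is the torsion subgroup of a quotient of the finitely
generated group \(\Pic(E)\), so it is finite. The cokernel is a torsion quotient of \(\rH^2(X,\Gm)/\Br(X)\).
This group is finitely generated by (\ref{para:invariants}), because the second pairing is non-degenerate
and takes integer values. So the cokernel is finite.

If \(\Br(Y)\) is finite, then all terms of \eqref{eq:MV} are finitely generated. Pair the unit groups with
zero and apply Lemma~\ref{lem:disc} to \eqref{eq:MV} and \eqref{eq:loc}. The groups in the second pairing
vanish for \(Z\) and \(E\). So the lemma gives the asserted relation for the function
\(T\mapsto q^{-\chi(T,\cO_T)}\Lambda(T)\). The same relation holds for \(T\mapsto q^{\chi(T,\cO_T)}\) by
Proposition~\ref{prop:MV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
We argue by induction on \(\dim X\), starting from the empty scheme. By Lemma~\ref{lem:nil-surfaces} we may
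assume \(X\) reduced. The Brauer group is a birational invariant of smooth projective surfaces
\cite[III, \S7]{Gro68}, and by Proposition~\ref{prop:smooth} so is condition (iv). We may therefore assume
that \(Y\) belongs to a resolution square \((X,Y,Z,E)\).

By induction the theorem holds for \(T\in\{Z,E\}\), and \(\Br(T)=0\) by Lemma~\ref{lem:curves}. So \(T\) satisfies
duality, \(\ord_{s=1}\zeta(T,s)=r(T)\) and \(\zeta^*(T)=\Lambda(T)\). Lemma~\ref{lem:blowup-surfaces} now shows
that \(X\) satisfies duality and that \(\Br(X)\to\Br(Y)\) has finite kernel and cokernel. Since
\(Y\setminus E\cong X\setminus Z\), we have
\[
  \zeta(X,s)\,\zeta(E,s)=\zeta(Y,s)\,\zeta(Z,s).
\]
Comparing this with Lemma~\ref{lem:blowup-surfaces} gives
\[
  \ord_{s=1}\zeta(X,s)-r(X)=\ord_{s=1}\zeta(Y,s)-r(Y),
\]
and, when \(\Br(Y)\) is finite, \(\zeta^*(X)/\Lambda(X)=\zeta^*(Y)/\Lambda(Y)\). Thus each of (i), (ii) and (iii)
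holds for \(X\) if and only if it holds for \(Y\), and Proposition~\ref{prop:smooth} completes the proof.
\end{proof}

\medskip\noindent\textbf{Examples.}\par\smallskip

\begin{example}[The tetrahedron]\label{ex:tetrahedron}
Let \(X=\{x_0x_1x_2x_3=0\}\subset\bbP^3_k\), with its four planes \(X_i\), six lines \(X_{ij}\) and four triple
points \(X_{ijl}\). It has \(4q^{2n}-2q^n+2\) points over \(\bbF_{q^n}\), so
\[
  \zeta(X,s)=\frac{(1-q^{1-s})^2}{(1-q^{2-s})^4(1-q^{-s})^2}.
\]
Thus \(\ord_{s=1}\zeta(X,s)=2\) and \(\zeta^*(X)=q^2/(q-1)^6\).

The resolution of \(\Gm\) by the sheaves of units on the \(X_i\), \(X_{ij}\) and \(X_{ijl}\) gives a spectral
sequence. Its row of units computes the cohomology of a \(2\)-sphere with coefficients in \(k^\times\). Its row
of Picard groups is the cochain complex \(\bbZ^4\to\bbZ^6\) of the complete graph \(K_4\), and its row of Brauer
groups is zero. The differential \(\bbZ\to k^\times\) vanishes because \(\cO(1)\) is defined on \(X\). Hence
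\[
  \Pic(X)=\bbZ,\qquad\Br(X)\cong k^\times,\qquad\rH^2(X,\Gm)/\Br(X)=\rH^1(K_4,\bbZ)\cong\bbZ^3 .
\]
All of \(\rH^2(X,\Gm)\) dies on the normalisation. On the side of cycles, the degree identifies \(\CH_1(X)\)
with \(\bbZ\), and \(\CH_1(X,1)\) is an extension of \(\rH_1(K_4,\bbZ)\) by \((k^\times)^4\). Modulo torsion and up to
sign, the second pairing is the evaluation of \(\rH^1(K_4,\bbZ)\) on \(\rH_1(K_4,\bbZ)\). So \(R_1=R_2=1\). Since
\(\chi(X,\cO_X)=2\), we find \(r(X)=3-1=2\) and \(\Lambda(X)=q^2/(q-1)^6\), in agreement with
Theorem~\ref{thm:surfaces}.
\end{example}

\begin{example}[Properness over \(\bbZ\) is needed]\label{ex:sharp}
Let \(T\) be the split square-zero thickening of \(\bbP^2_k\) by \(\cO(-3)\), and put \(X=T\times_k\bbA^1_k\). The
sequence \eqref{eq:relative} for \(X_\red\subset X\) splits. So the kernel of
\(\rH^2(X,\Gm)\to\rH^2(X_\red,\Gm)\) is
\[
  \rH^2(\bbP^2_k\times\bbA^1_k,\cO(-3))\cong k[t],
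\]
an infinite torsion group.

Next let \(X\) be the non-projective square-zero thickening of \(\bbP^2_\bbQ\) by \(\cO(-3)\) described in
\cite[III, Exercise~5.9]{Hartshorne}. The boundary map
\(\bbZ=\Pic(\bbP^2_\bbQ)\to\rH^2(\bbP^2_\bbQ,\cO(-3))=\bbQ\) is injective. So the kernel of
\(\Br(X)\to\Br(X_\red)\) is isomorphic to \(\bbQ/\bbZ\), although \(X\) is proper over \(\bbQ\).
\end{example}

\begin{rem}
The finiteness of the cokernel in Theorem~\ref{thm:surfaces} cannot be extended to dimension three without
proving the Tate conjecture for surfaces. Let \(X\) be a projective cone over a smooth projective surface
\(S/k\), and let \(Y\) be the blow-up of the vertex. Then \(Y\) is a \(\bbP^1\)-bundle over \(S\), and restriction to
the exceptional divisor identifies \(\Br(Y)\) with \(\Br(S)\). That divisor maps to a closed point of \(X\), so
\(\Br(X)\to\Br(Y)\) is zero and its cokernel is \(\Br(S)\).
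\end{rem}

\end{document}
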